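\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Codimension estimates for Willmore surfaces]{Linear codimension estimates for Willmore surfaces and stabilization of the Willmore problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.} \textit{We prove that a closed connected Willmore surface in $\R^n$ lies in an affine subspace of dimension at most $C\int|A|^2d\mu$, where $C$ is universal. The linear order is optimal. Consequently the least Willmore energy in genus $\gamma$ is independent of $n$ for $n\ge C(\gamma+1)$. For energy at most $8\pi-\delta$ the dimension is bounded in terms of $\delta$ alone. This reduces the orientable case of Kusner's $6\pi$ conjecture, in all codimensions, to finitely many genera in one fixed dimension.}

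\medskip
\noindent\textbf{Keywords.} Willmore surface, Codimension, Carleman estimate

\medskip
\noindent\textbf{MSC2020.} 53C42, 49Q10, 35B60

\tableofcontents

\section{Introduction}
Let $f:\Sigma\to\R^n$ be a smooth immersion of a closed connected surface, with induced metric $g$, area measure $\mu$, second fundamental form $A$ and mean curvature $H=\operatorname{tr}A=\Delta f$. Its Willmore energy and total curvature are
\[
\W(f)=\frac14\int_\Sigma|H|^2d\mu,\qquad E(f)=\int_\Sigma|A|^2d\mu=4\W(f)-4\pi\chi(\Sigma).
\]
Critical points of $\W$ are called Willmore surfaces. We write $\dim f$ for the dimension of the affine hull of $f(\Sigma)$.

Let $\beta^n_\gamma$ be the infimum of $\W$ over orientable surfaces of genus $\gamma$ in $\R^n$, $n\ge3$. It is attained by a smooth surface \cite{S,BaK}, and
\[
8\pi>\beta^3_\gamma\ge\beta^4_\gamma\ge\beta^5_\gamma\ge\cdots\ge4\pi,
\]
where the first inequality comes from Lawson's surfaces \cite{K89}. It is a basic question whether additional dimensions lower the energy.

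The question also arises in quantitative rigidity. Bi and Zhou \cite{BZ} proved the optimal estimate for the distance to a round sphere of an integral varifold with $\W<4\pi+\delta_0^2(n)$. They found $\delta_0^2(3)=2\pi$, and observed that for $n\ge4$ the value of $\delta_0(n)$ is tied to the following conjecture, which Kusner \cite{K96} stated for $n=4$.

\begin{conj}\label{kusner}
If $f:\Sigma\to\R^n$ has $\W(f)<6\pi$, then $\Sigma$ is a sphere.
\end{conj}

Marques and Neves \cite{MN} proved $\beta^3_\gamma\ge2\pi^2$ for $\gamma\ge1$. Recently Ni and Wang \cite{NW} proved $\beta^n_1=2\pi^2$ for all $n$, and Bernstein--Ketover \cite{BeK} and Carlotto--Li--Wang \cite{CLW} settled Conjecture \ref{kusner} for surfaces in $\R^4$ with nonzero normal Euler number. For $\gamma\ge2$, to our knowledge, it was not known whether $\beta^n_\gamma$ ever stops decreasing in $n$.

For minimal surfaces in spheres, which form a special class of Willmore surfaces, the codimension is controlled by the heat kernel comparison of Cheng, Li and Yau \cite{CLY}. Wang and Xie gave the following explicit form.

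\begin{theorem}[\cite{CLY,WX}]
A closed minimal surface which is linearly full in $\mathbb S^N$ has area greater than $\frac{9\pi}{20}(N+5)$.
\end{theorem}

Colding and Minicozzi proved codimension bounds for minimal submanifolds \cite{CM1} and for self-shrinkers \cite{CM2}, and Karpukhin and Stern \cite{KSt} proved a stabilization theorem for harmonic maps into spheres. In these results the coordinate functions solve a second order equation. On a Willmore surface they solve a fourth order equation without a maximum principle, and $E(f)$ controls its coefficients only in the critical space $L^1$. Our main result is a codimension bound for all closed Willmore surfaces.

\begin{theorem}\label{main}
There is a universal constant $C$ such that every closed connected Willmore surface $f:\Sigma\to\R^n$, orientable or not, satisfies
\[
\dim f\le C\int_\Sigma|A|^2d\mu .
\]
\end{theorem}

Nothing is assumed about the conformal class, the Morse index or the size of the energy. The linear order is optimal already for spheres (Proposition \ref{sharp}). For minimizers we obtain the following.

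\begin{corollary}\label{stab}
There is a universal integer $C_0\ge 3$ such that every Willmore minimizer of genus $\gamma$, in any $\R^n$, lies in an affine subspace of dimension at most $n_\gamma=C_0(\gamma+1)$. In particular $\beta^n_\gamma=\beta_\gamma^{n_\gamma}$ for all $n\ge n_\gamma$.
\end{corollary}

Below $8\pi$ the dependence on the topology can be removed.

\begin{theorem}\label{below}
For every $\delta>0$ there is $C(\delta)$, independent of $n$ and $\Sigma$, such that every closed connected Willmore surface with $\W(f)\le8\pi-\delta$ satisfies $\dim f+|\chi(\Sigma)|\le C(\delta)$. Consequently there are universal integers $n_0,\gamma_0$ with
\[
\inf_{n\ge3,\ \gamma\ge1}\beta^n_\gamma=\min_{1\le\gamma\le\gamma_0}\beta^{n_0}_\gamma .
\]
\end{theorem}

Thus the orientable case of Conjecture \ref{kusner} holds for all $n$ if it holds for $\gamma\le\gamma_0$ in $\R^{n_0}$. The same is true of the inequality $\W\ge2\pi^2$ in positive genus. We do not prove Conjecture \ref{kusner} itself, and we do not compute the constants.

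The idea is as follows. If $\dim f$ is large, some coordinate function vanishes to high order at a point, as in Cheng's multiplicity bound \cite{Ch}. We bound this order by rewriting the equation as a $\bar\partial$-system with an $L^2$ potential. That requires a weight $m\ge|H|^2$ whose integral and curvature are controlled by $E(f)$. Rivi\`ere's conservation law \cite{R} gives locally a function $L$ for which $H+iL$ is almost holomorphic, so $|H+iL|^2$ is a natural candidate. But $L$ has periods, and its size is not controlled across long necks, which may carry energy (see \cite{LR}). The main new step is to construct a global approximate $L$ with an $L^2$ bound.

Section \ref{sec:pre} collects the tools. Section \ref{sec:L} constructs $L$. Section \ref{sec:proof} proves Theorem \ref{main} and Corollary \ref{stab}, and Section \ref{sec:8pi} proves Theorem \ref{below}. Section \ref{sec:sharp} shows that the order is sharp.

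\section{Preliminaries}\label{sec:pre}
Constants $C,c>0$ are universal unless a dependence is indicated. In particular they never depend on $n$. We write $d$ for the intrinsic distance, $B(x,r)$ for intrinsic balls and $B_r(p)$ for balls in $\R^n$. The Gauss curvature satisfies $|K|\le\frac12|A|^2$. Also $E\ge2\W\ge8\pi$, and so $\gamma\le E/4\pi$ in the orientable case.

Simon's monotonicity formula \cite{S} gives, for all $p\in\R^n$ and $r>0$,
\begin{gather}
\int_\Sigma\Big|\frac H4+\frac{(f-p)^\perp}{|f-p|^2}\Big|^2d\mu\le\frac14\W(f),\label{mono1}\\
\frac{\mu(f^{-1}(B_r(p)))}{r^2}+\int_\Sigma\frac{|(f-p)^\perp|^2}{|f-p|^4}d\mu\le C\W(f).\label{mono2}
\end{gather}

The Willmore equation is $\Delta^\perp H+\langle H,\mathring A_{ij}\rangle\mathring A_{ij}=0$, where $\mathring A=A-\frac12Hg$. Put $T=2\langle H,A\rangle-\frac12|H|^2g$, and define an $\R^n$-valued $1$-form by
\begin{equation}\label{current}
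\omega_i=\partial_iH+T_{ij}\partial_jf=\nabla_i^\perp H+\langle H,\mathring A_{ij}\rangle\partial_jf
\end{equation}
in an orthonormal frame. The tangential part of $\dv\omega$ vanishes by the Codazzi equation $\nabla_i\mathring A_{ij}=\frac12\nabla_j^\perp H$, and the normal part is the Willmore operator. So a Willmore surface satisfies $\dv\omega=0$, which is Rivi\`ere's conservation law \cite{R}. Hence every affine function $\phi=\langle b,f\rangle+b_0$ solves the same scalar equation
\begin{equation}\label{fourth}
\Delta^2\phi+\dv(T\nabla\phi)=0,\qquad |T|\le C|H||A|.
\end{equation}

Suppose $|A|\le\kappa/r$ on $B(x,r)$, where $\kappa\le\frac1{10}$. The tangent planes on this ball make an angle at most $\kappa$ with the one at $x$. Lifting radial segments, we see that a domain between $B(x,(1-\kappa)r)$ and $B(x,r)$ is a graph over a disc in the tangent plane at $x$:
\begin{equation}\label{graph}
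f=f(x)+(y,u(y)),\quad |y|<(1-\kappa)r,\qquad |Du|\le2\kappa,\quad|D^2u|\le C|A|.
\end{equation}
For fixed $n$ the next estimate is due to Kuwert and Sch\"atzle \cite{KS}. We need constants independent of $n$.

\begin{lemma}\label{reg}
If $f$ is Willmore and $|A|\le\frac1{10r}$ on $B(x,r)$, then for all $k\ge0$
\[
r^{2k+2}|\nabla^kA|^2(x)\le C_k\int_{B(x,r)}|A|^2d\mu .
\]
\end{lemma}
\begin{proof}
Take $r=1$ and use \eqref{graph}, shrinking the disc at each step. The $g_{ij}$ are uniformly Lipschitz and $T$ is uniformly bounded. If $\phi$ solves \eqref{fourth}, the interior $W^{1,4}$ estimate for $\Delta\phi$ gives
\[
\|\Delta\phi\|_{C^{0,1/2}}\le C\big(\|\Delta\phi\|_{L^2}+\|D\phi\|_{L^4}\big)\le C\|\phi\|_{W^{2,2}}.
\]
This applies to $\phi=y^1,y^2$. So $\Delta=g^{ij}\partial_{ij}+(\Delta y^l)\partial_l$ has uniformly H\"older coefficients, and Schauder's estimate gives, for $k=0$,
\begin{equation}\label{schauder}
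\|\phi\|_{C^{k+2,1/2}}\le C_k\|\phi\|_{W^{2,2}}.
\end{equation}
A component $u^\alpha$ minus any affine function of $y$ solves \eqref{fourth}. By Poincar\'e's inequality, \eqref{schauder} therefore gives $\|D^2u^\alpha\|_{C^{k,1/2}}\le C_k\|D^2u^\alpha\|_{L^2}$. Squaring and summing over $\alpha$, we get
\begin{equation}\label{vector}
\|D^2u\|_{C^{k,1/2}}\le C_k\|D^2u\|_{L^2}\le C_k .
\end{equation}
Now $g$ and $T$ are fixed smooth functions of the inner products of the first and second derivatives of $u$. So \eqref{vector} bounds $g$ in $C^{k+1,1/2}$ and $T$ in $C^{k,1/2}$. Then \eqref{fourth} bounds $\Delta\phi$, and in particular $\Delta y^l$, in $C^{k+1,1/2}$, and \eqref{schauder} follows for $k+1$. By induction \eqref{vector} holds for all $k$, which implies the lemma.
\end{proof}

The next lemma is a variant of the Fiala--Hartman inequality \cite{Ha}.

\begin{lemma}\label{distance}
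Let $\Sigma$ be any closed connected Riemannian surface, $Z\subset\Sigma$ a nonempty finite set and $r_z>0$ for $z\in Z$. Put $\rho=\min_{z\in Z}(d(\cdot,z)+r_z)$ and $N=\#Z+\int|K|d\mu$. Then
\begin{enumerate}
\item $\Delta\log\rho$ is a measure of total variation at most $CN$;
\item if all $r_z=1$, then $\int\rho^{-3}d\mu\le CN$.
\end{enumerate}
\end{lemma}
\begin{proof}
Discarding points which do not affect $\rho$, we may assume $r_z<r_{z'}+d(z,z')$ for $z\ne z'$. For a unit vector $e\in T_z\Sigma$ let $(0,t_e)$ be the largest interval on which $\rho(\exp te)=t+r_z$. These open segments are disjoint and cover $\Sigma$ up to a null set. On them $d\mu=j\,dt\,de$, where $j''=-Kj$, $j(0)=0$, $j'(0)=1$. Put $k_e=\int_0^{t_e}|K|j\,dt$. Since $(j/t)'=-t^{-2}\int_0^tsKj\,ds$, we have
\[
\int_0^{t_e}|(j/t)'|\,dt\le k_e,\qquad j/t\le1+k_e .
\]
The second inequality gives (2).

The function $\rho$ is locally semiconcave away from $Z$, and equals $d(\cdot,z)+r_z$ near $z$. So $\Delta\log\rho$ is a measure with nonpositive singular part. Using $d(\cdot,z)+r_z$ as an upper barrier, its density satisfies almost everywhere
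\[
j\,\Delta\log\rho\le\Big(\frac j{t+r_z}\Big)'\le|(j/t)'|+\frac jt\,\frac{r_z}{(t+r_z)^2}.
\]
Hence its positive part has mass at most $\sum_z\int(1+2k_e)\,de\le2\pi N$. The total mass is zero, so (1) follows.
\end{proof}

The heat semigroup commutes with $\Delta$ and does not increase total variation. Thus $\log\rho$ is a uniform limit of smooth functions satisfying the bound in (1).

Finally we need a bound on vanishing orders. It is a Carleman--H\"ormander estimate, and plays the role of the quaternionic Pl\"ucker inequality of \cite{FLPP}. We normalize the curvature $\kappa$ of a Hermitian holomorphic line bundle by $\Delta\log|e|=-\kappa$ for local holomorphic frames $e$.

\begin{lemma}\label{carleman}
Let $\Sigma$ be closed, connected and oriented. Let $\psi=(\psi_1,\psi_2)$ be a smooth section of a sum of two Hermitian holomorphic line bundles with curvatures $\kappa_1,\kappa_2$. Suppose $|\bar\partial\psi|\le a|\psi|$ with $a$ continuous. If $|\psi|=O(d(\cdot,p)^k)$ at some point $p$, where
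\[
2\pi k>\int_\Sigma\big(a^2+|\kappa_1|+|\kappa_2|\big)d\mu,
\]
then $\psi\equiv0$.
\end{lemma}
\begin{proof}
Choose a smooth $V>a^2+|\kappa_1|+|\kappa_2|$ with $\int V<2\pi k$, and solve $\Delta u=V-(\int V)\delta_p$. Then $e^u|\psi|=O(d(\cdot,p)^\alpha)$ for some $\alpha>0$. Multiplying the metrics by $e^{2u}$ changes $\kappa_i$ to $\kappa_i-V$ away from $p$. So for a cut-off function $\eta$ vanishing near $p$, the Bochner--Kodaira identity gives
\[
\int(V-\kappa_i)|\eta\psi_i|^2e^{2u}d\mu\le\int|\bar\partial(\eta\psi_i)|^2e^{2u}d\mu .
\]
Take $\eta=1$ outside $B(p,r)$ with $|d\eta|\le C/r$, sum over $i$ and let $r\to0$. We obtain $\int(V-a^2-|\kappa_1|-|\kappa_2|)|\psi|^2e^{2u}d\mu\le0$.
\end{proof}

\section{An approximate conjugate of the mean curvature}\label{sec:L}
On an oriented Willmore surface the form $*\omega$ is closed. We show that it has an approximate primitive with bounds linear in $E=E(f)$.

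\begin{theorem}\label{conjugate}
Let $f:\Sigma\to\R^n$ be a closed connected oriented Willmore surface. There are smooth functions $m_0:\Sigma\to(0,\infty)$ and $L:\Sigma\to\R^n$ with
\[
\int_\Sigma\Big(m_0+|\Delta\log m_0|+|L|^2+\frac{|dL-*\omega|^2}{m_0}\Big)d\mu\le CE .
\]
\end{theorem}
\begin{proof}
We use two small universal constants $0<\varepsilon\le\theta\le\frac1{100}$, which are fixed at the end of Step 3. Until then $C$ does not depend on them.

\smallskip
\noindent\emph{Step 1. The curvature scale.} Put $r_y=\varepsilon/|A(y)|\in(0,\infty]$ and
\[
\rho_0(x)=\min_{y\in\Sigma}\big(d(x,y)+r_y\big).
\]
This function is positive and $1$-Lipschitz, and $|A|\le\varepsilon/\rho_0$. Call $y$ a \emph{centre} if $\rho_0(y)=r_y$. By the triangle inequality, the minimum is always attained at a centre. For a centre $z$ we have $|A|\le2\varepsilon/r_z$ on $B(z,r_z/2)$, so Lemma \ref{reg} gives $\int_{B(z,r_z/2)}|A|^2d\mu\ge c\varepsilon^2$.

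Let $Z$ be a maximal set of centres for which these balls are disjoint, and put
\[
\rho=\min_{z\in Z}\big(d(\cdot,z)+r_z\big).
\]
For each centre $y$ there is $z\in Z$ with $|r_y-r_z|\le d(y,z)\le\frac12(r_y+r_z)$. Then $r_z\le3r_y$ and $d(y,z)\le2r_y$, so $\rho\le5\rho_0$. With Lemma \ref{distance} we obtain
\begin{equation}\label{scale}
|A|\le\frac{5\varepsilon}\rho,\qquad \#Z+|\Delta\log\rho|(\Sigma)\le C\varepsilon^{-2}E .
\end{equation}
By \eqref{current} and Lemma \ref{reg}, $\rho^4|\omega|^2(x)\le C\int_{B(x,\rho(x)/4)}|A|^2d\mu$. If $y$ lies in this ball, then $\rho(y)$ is comparable to $\rho(x)$ and $x\in B(y,\rho(y)/3)$. All these balls have area at most $C\rho^2$. So, using Fubini's theorem,
\begin{equation}\label{omega}
|\omega|\le C\rho^{-2},\qquad\int_\Sigma\rho^2|\omega|^2d\mu\le CE .
\end{equation}

\smallskip
\noindent\emph{Step 2. Conical points.} Call $x$ \emph{conical} if
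\begin{itemize}
\item[(i)] $\rho(x)=d(x,z)+r_z$ for some $z\in Z$ with $r_z\le\varepsilon\rho(x)$, and
\item[(ii)] $|\Delta\log\rho|\big(B(x,\rho(x)/4)\big)\le\varepsilon$.
\end{itemize}
We claim that if $\varepsilon\le\varepsilon(\theta)$, then for each conical $x$ there is a point $P_x$ in the affine tangent plane at $x$ such that
\begin{equation}\label{cone}
\big|\rho-|f-P_x|\big|\le\theta\rho(x)\qquad\text{on }B(x,\rho(x)/10).
\end{equation}

Otherwise take counterexamples with $\varepsilon\to0$, in arbitrary dimensions, scaled so that $\rho(x)=1$. On $B(x,1-t)$ we have $|A|\le5\varepsilon/t$. So the charts \eqref{graph} exhaust the unit disc, and $|u|+|Du|\to0$ locally uniformly. A subsequence of the $\rho$ converges to a positive $1$-Lipschitz function $\rho_\infty$ on the open disc, with $\rho_\infty(0)=1$. By (i), the segments from $x$ to $z$ subconverge to a radius along which $\rho_\infty$ decreases to $0$. If $P$ is its endpoint, then $\rho_\infty(y)\le|y-P|$, with equality at $y=0$. By (ii), $\log\rho_\infty$ is harmonic on $\{|y|<\frac14\}$. The maximum principle gives $\rho_\infty=|y-P|$ there. This contradiction proves the claim.

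\smallskip
\noindent\emph{Step 3. An approximate dilation field.} Take a maximal set of conical points $x_i$ such that the balls $B(x_i,\rho_i/100)$ are disjoint, where $\rho_i=\rho(x_i)$. The union $U$ of the balls $B(x_i,\rho_i/40)$ contains every conical point. By \eqref{graph}, the balls $B(x_i,\rho_i/20)$ have bounded overlap. Let $\chi_i$ be a smooth partition of unity on $U$ subordinate to them, with $|d\chi_i|\le C/\rho$. On $U$ define
\[
P=\sum_i\chi_iP_{x_i},\qquad X=(f-P)^\top .
\]

Suppose $x\in B(x_i,\rho_i/20)\cap B(x_k,\rho_k/20)$, and consider $h=|f-P_{x_i}|^2-|f-P_{x_k}|^2$ on $B(x,\rho(x)/30)$. By \eqref{cone}, $|h|\le C\theta\rho^2$. Since $h$ is an affine function of $f$, \eqref{scale} gives $|\nabla^2h|\le C\varepsilon$. Taylor's formula along geodesics now yields, at $x$,
\[
2|(P_{x_k}-P_{x_i})^\top|=|\nabla h|\le C\theta\rho .
\]
As $\sum d\chi_i=0$, it follows that $|(dP)^\top|\le C\theta$. Moreover $|(f-P_{x_i})^\perp|\le C\varepsilon\rho$ at $x$, by \eqref{graph}. Hence $\big||X|-\rho\big|\le C\theta\rho$. Finally, for tangent vectors $e,e'$,
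\[
\langle\nabla_eX,e'\rangle=\langle e,e'\rangle-\langle\partial_eP,e'\rangle+\langle f-P,A(e,e')\rangle .
\]
We can therefore fix $\theta$, and then $\varepsilon$, so that on $U$
\begin{equation}\label{field}
\tfrac12\rho\le|X|\le2\rho,\qquad\|\nabla X-\mathrm{id}\|_{\mathrm{op}}\le\tfrac1{10}.
\end{equation}

\smallskip
\noindent\emph{Step 4. The weight $m_0$.} Let $Z'$ be a maximal set of points violating (ii) whose balls $B(x,\rho(x)/4)$ are disjoint. By \eqref{scale}, $S=Z\cup Z'$ has at most $CE$ points. Choose a smooth $v$ with $|v-\log\rho|\le\log2$ and $\int|\Delta v|d\mu\le CE$. The metric $\hat g=e^{-2v}g$ has curvature form $(K+\Delta v)d\mu$, of total variation at most $CE$. Put
\[
s=1+\dist_{\hat g}(\cdot,S),\qquad\text{so that }|ds|_g\le2/\rho .
\]
If $x$ violates (i), a segment realizing $\rho(x)$ joins it to $Z$ and has $\hat g$-length at most $2\log(1/\varepsilon)$. If $x$ violates (ii), its ball meets the ball of a point of $Z'$, so $\dist_{\hat g}(x,Z')\le2$. Hence $\{s>R_0\}\subset U$ for a universal $R_0$.

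Apply Lemma \ref{distance} to $(\Sigma,\hat g)$ and $S$. The measure $\Delta w\,d\mu$ is conformally invariant, so there is a smooth $w$ with $|w-\log s|\le1$ and $\int|\Delta w|d\mu\le CE$. Define $m_0=e^{-2v-3w}$. Using also part (2) of the lemma, we have
\begin{equation}\label{m0}
m_0\ge c\rho^{-2}s^{-3},\qquad\int_\Sigma\big(m_0+|\Delta\log m_0|\big)d\mu\le CE .
\end{equation}

\smallskip
\noindent\emph{Step 5. The function $L$.} Let $\Phi_t$ be the flow of $X$, and put $\tau=\frac18(s-2R_0)_+$. Along the flow, $s$ changes at rate at most $4$. So if $\tau(x)>0$, then $\Phi_t(x)$ exists and stays in $\{s>R_0\}$ for $0\le t\le\tau(x)$. For these $t$, \eqref{field} gives
\[
e^{0.9t}\le\frac{|X|\circ\Phi_t}{|X|}\le e^{1.1t},\quad\rho\circ\Phi_t\ge\tfrac14e^{0.9t}\rho,\quad\|d\Phi_t\|_{\mathrm{op}}\le e^{1.1t},\quad\det d\Phi_t\ge e^{1.8t}.
\]
Define the Lipschitz maps
\[
\Psi(x)=\Phi_{\tau(x)}(x),\qquad L(x)=-\int_0^{\tau(x)}(*\omega)(X)(\Phi_t(x))\,dt,
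\]
with $\Psi(x)=x$ and $L(x)=0$ where $\tau=0$. Since $*\omega$ is closed, $dL=*\omega-\Psi^*(*\omega)$ almost everywhere. We have $\|d\Psi\|_{\mathrm{op}}\le e^{1.1\tau}+(|X|\circ\Psi)|d\tau|\le2e^{1.1\tau}$. By \eqref{omega} and \eqref{m0},
\[
|dL-*\omega|\le C\rho^{-2}e^{-1.8\tau}e^{1.1\tau}\le C\rho^{-2}s^{-3}\le Cm_0 .
\]
Hence $\int|dL-*\omega|^2m_0^{-1}d\mu\le CE$.

The map $\Phi_t$ is injective on $\{\tau>t\}$. So Minkowski's inequality, the Jacobian bound and \eqref{omega} give
\[
\|L\|_{L^2}\le2\int_0^\infty\big\|(\rho|\omega|)\circ\Phi_t\big\|_{L^2(\{\tau>t\})}dt\le2\|\rho\omega\|_{L^2}\int_0^\infty e^{-0.9t}dt\le C\sqrt E .
\]
Replacing $L$ by a smooth function close to it in $W^{1,2}$ finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}
Passing to the orientation cover doubles $E$ and preserves $\dim f$, so we assume that $\Sigma$ is oriented. With the convention $*dx=dy$, the form $\alpha+i*\alpha$ has type $(1,0)$ for every real $1$-form $\alpha$. We first construct the weight.

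\begin{pro}\label{weight}
There are a smooth function $m>|H|^2$ and a smooth real $1$-form $\sigma$ such that
\[
\int_\Sigma\big(m+|\sigma|^2+|\dv(d\log m-\sigma)|\big)d\mu\le CE .
\]
\end{pro}
\begin{proof}
Take $m_0$ and $L$ from Theorem \ref{conjugate}. Put $\Xi=H+iL$, with values in $\mathbb C^n$, and $m=m_0+|\Xi|^2$. Then $m>|H|^2$ and $\int m\,d\mu\le CE$. Since $(\omega+i*\omega)^{0,1}=0$, \eqref{current} gives $|\bar\partial\Xi|\le|T|+|dL-*\omega|$. As $|T|\le C|A|\sqrt m$,
\begin{equation}\label{dbarXi}
\int_\Sigma\frac{|\bar\partial\Xi|^2}m\,d\mu\le CE .
\end{equation}

Let $\xi$ be a holomorphic coordinate, and let $\langle\cdot,\cdot\rangle$ be the Hermitian product, linear in the first variable. Put
\[
p=\frac{\langle\Xi_\xi,\Xi\rangle+(m_0)_\xi}m,\qquad q=\frac{\langle\Xi_{\bar\xi},\Xi\rangle}m,\qquad\sigma=2\bar q\,d\xi+2q\,d\bar\xi .
\]
The form $\sigma$ is globally defined, and $\int|\sigma|^2d\mu\le CE$ by \eqref{dbarXi}. We have $(\log m)_\xi=p+\bar q$, so the $(1,0)$-part of $d\log m-\sigma$ is $(p-\bar q)d\xi$. Thus
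\[
\dv(d\log m-\sigma)\,d\mu=4\operatorname{Re}(p_{\bar\xi}-q_\xi)\,d\xi^1d\xi^2 .
\]
When we differentiate $mp$ and $mq$ and subtract, the terms containing $\Xi_{\xi\bar\xi}$ cancel:
\[
m(p_{\bar\xi}-q_\xi)=|\Xi_\xi|^2-|\Xi_{\bar\xi}|^2+(m_0)_{\xi\bar\xi}-m|p|^2+m|q|^2 .
\]
By Cauchy--Schwarz, $m|p|^2\le|\Xi_\xi|^2+|(m_0)_\xi|^2/m_0$. So the right side is at least $-|\Xi_{\bar\xi}|^2+m_0(\log m_0)_{\xi\bar\xi}$, and
\[
\dv(d\log m-\sigma)\ge-C\frac{|\bar\partial\Xi|^2}m-|\Delta\log m_0| .
\]
The left side has integral zero, so its $L^1$ norm is at most $CE$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\dim f=n$. Fix $x_0\in\Sigma$. Let $\mathcal V$ be the space of functions $\phi=\langle b,f-f(x_0)\rangle$ for which the closed form $\langle b,*\omega\rangle$ is exact. This imposes at most $2\gamma$ linear conditions on $b$, so $\dim\mathcal V\ge n-2\gamma$.

Let $\mathcal V_k\subset\mathcal V$ consist of the functions vanishing to order at least $k$ at $x_0$. By \eqref{fourth}, the degree $k$ Taylor term of $\phi\in\mathcal V_k$ in normal coordinates is biharmonic. The homogeneous biharmonic polynomials of a given degree in two variables form a space of dimension at most $4$. Hence $\dim(\mathcal V_k/\mathcal V_{k+1})\le4$, and
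\begin{equation}\label{count}
n\le2\gamma+4k+\dim\mathcal V_k .
\end{equation}

Let $\phi\in\mathcal V_k$ with $k\ge3$. Choose $\ell$ with $d\ell=\langle b,*\omega\rangle$ and $\ell(x_0)=0$, and put $\zeta=\Delta\phi+i\ell$. Since $\langle b,\omega\rangle=d\Delta\phi+T(\nabla\phi,\cdot)$, we have
\[
|\zeta|=O(d(\cdot,x_0)^{k-2}),\qquad|\bar\partial\zeta|\le|T||d\phi|\le C|A|\sqrt m\,|d\phi| .
\]
Let $\psi_1=\partial\phi$, a section of the canonical bundle, whose curvature is $\kappa_1=-K$. Then
\[
|\bar\partial\psi_1|\le C|\Delta\phi|\le C\sqrt m\,|\psi_2|,\qquad\text{where }\psi_2=\zeta/\sqrt m .
\]
Regard $\psi_2$ as a section of the trivial Hermitian line bundle with the holomorphic structure $\bar\partial+\vartheta^{0,1}$, where $\vartheta=\frac12(d\log m-\sigma)$. Its local holomorphic frames are $e^{-h}$ with $\bar\partial h=\vartheta^{0,1}$, so its curvature is $\kappa_2=\Delta\operatorname{Re}h=\dv\vartheta$. Moreover
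\[
\big|(\bar\partial+\vartheta^{0,1})\psi_2\big|=\Big|\frac{\bar\partial\zeta}{\sqrt m}-\frac12\sigma^{0,1}\psi_2\Big|\le C|A||\psi_1|+|\sigma||\psi_2| .
\]

So $\psi=(\psi_1,\psi_2)$ satisfies the differential inequality of Lemma \ref{carleman} with $a^2=C(m+|A|^2+|\sigma|^2)$. Proposition \ref{weight} gives
\[
\int_\Sigma\big(a^2+|\kappa_1|+|\kappa_2|\big)d\mu\le C_1E
\]
for a universal $C_1$. Take the least integer $k$ with $2\pi(k-2)>C_1E$. Then $\psi\equiv0$, hence $\phi\equiv0$, and so $\mathcal V_k=0$. Since $E\ge8\pi$ and $\gamma\le E/4\pi$, \eqref{count} gives $n\le CE$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stab}]
A minimizer of genus $\gamma$ is a Willmore surface with $E=4\beta^n_\gamma+8\pi(\gamma-1)<8\pi(\gamma+3)$. Theorem \ref{main} gives the dimension bound. Minimizers exist for every $n$ and $\gamma$ \cite{S,BaK}, so $\beta^{n_\gamma}_\gamma\le\beta^n_\gamma$. For $n\ge n_\gamma$ the reverse inequality is trivial.
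\end{proof}

\section{Energy below $8\pi$}\label{sec:8pi}
To prove Theorem \ref{below} it remains to bound $\chi(\Sigma)$ independently of $n$. For orientable surfaces in a fixed $\R^n$ such a bound is due to Kuwert, Li and Sch\"atzle \cite{KLS}. We follow their idea, but take limits in Hilbert space. Fix $\delta>0$. All surfaces $f,f_j$ in this section are closed connected Willmore surfaces with $\W\le8\pi-\delta$.

\begin{lemma}\label{flat}
There is no sequence $f_j:\Sigma_j\to\R^{n_j}$ with points $x_j\in f_j^{-1}(0)$, sets $Y_j\subset\R^{n_j}$ of bounded cardinality and a number $r>0$ such that
\begin{enumerate}
\item $|A_j(x_j)|\ge r$, $\dist(0,Y_j)\ge r$ and $\int_{B(x_j,r)}|H_j|^2d\mu_j\to0$;
\item for every $R$, $\limsup_j\sup_{\Sigma_j(R)}|A_j|<\infty$, where
\[
\Sigma_j(R)=\{|f_j|\le R,\ \dist(f_j,Y_j)\ge1/R\}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose there is one. We pass to subsequences freely and discard points of $Y_j$ tending to infinity. By \eqref{mono2}, \eqref{graph} and \eqref{vector}, each $\Sigma_j(R)$ is covered by boundedly many graphical discs of definite size, with uniform bounds on all derivatives. By a diagonal argument, the components through $x_j$ converge, as $j\to\infty$ and then $R\to\infty$, to a connected surface $M$. On $M$ all inner products among the values of $f_j$ and the points of $Y_j$ converge smoothly. Their limit is a positive semidefinite kernel, so it is realized by a smooth immersion $F:M\to\ell^2$ and a finite set $Y\subset\ell^2$.

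The area bound in \eqref{mono2} passes to $F$. The sets $\{|F|\le R,\ \dist(F,Y)\ge1/R\}$ are compact, by this bound and because each of their points is the centre of a disc of definite size. By (1), $F$ is not totally geodesic and $H=0$ on an open set. By \eqref{fourth}, $|\Delta H|\le C'(|H|+|dH|)$ with $C'$ locally bounded. Aronszajn's Carleman inequality \cite{Ar}, summed over the components, shows that $H\equiv0$. Cutting off near $Y$ and using the area bound, we see that $F$ is stationary across $Y$.

Next we show that $F(M)$ spans a finite dimensional space, by the argument of \cite{CM1,Li}. Take $k$ linear functions which are independent on $M$, and let $Q_t$ be their Gram matrix in $L^2(\{|F|<t\})$. It is positive definite for large $t$, and $\det Q_t=O(t^{4k})$. So $0<\det Q_{2t}\le32^k\det Q_t$ for some $t$. Let $\phi_1,\dots,\phi_k$ be a $Q_{2t}$-orthonormal basis of their span. The square of a linear function is subharmonic on $M$, so the mean value inequality gives $\sum\phi_i^2\le1/(\pi t^2)$ on $\{|F|<t\}$. By the inequality of arithmetic and geometric means,
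\[
\frac k{32}\le\operatorname{tr}(Q_{2t}^{-1}Q_t)=\int_{\{|F|<t\}}\sum_i\phi_i^2\,d\mu\le C .
\]

Thus $F$ defines a stationary integral varifold in a Euclidean space. The associated chain mod $2$ has boundary supported in a finite set, so it is a cycle. Apply \eqref{mono1} to $f_j$, with $p$ a unit vector in an additional orthogonal direction. Fatou's lemma and the monotonicity formula show that the density $\Theta$ of $F$ at infinity satisfies
\[
\pi\Theta=\int_M\frac{|(F-p)^\perp|^2}{|F-p|^4}d\mu\le2\pi-\frac\delta4 .
\]

A limit of stationary integral varifolds which are cycles mod $2$ is again a cycle mod $2$ \cite{Wh}. This applies to a tangent cone of $F$ at infinity. Its link is a stationary integral $1$-varifold, hence a finite geodesic net \cite{AA}. The number of arcs leaving any point of the net, counted with multiplicity, is even and at most $2\Theta<4$. So the link is a disjoint union of great circles of multiplicity one. Its length is $2\pi\Theta<4\pi$, so $\Theta=1$ and $F$ is planar. This is a contradiction.
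\end{proof}

\begin{proof}[Proof of Theorem \ref{below}]
\emph{Step 1.} There is $\eta=\eta(\delta)>0$ such that
\begin{equation}\label{allard}
\int_{f^{-1}(B_r(p))}|H|^2d\mu\le\eta\quad\Longrightarrow\quad|A|\le\frac1{\eta r}\ \text{ on }f^{-1}(B_{r/2}(p)).
\end{equation}
Otherwise take counterexamples $f_j$ with $\eta=1/j$, $p=0$ and $r=1$. Let $x_j$ maximize $(1-|f_j|)|A_j|$. Translate and rescale so that $f_j(x_j)=0$ and $|A_j(x_j)|=1$. Then $|A_j|\le2$ on $\{|f_j|\le j/4\}$, which contradicts Lemma \ref{flat} with $Y_j=\emptyset$.

\smallskip
\noindent\emph{Step 2.} Let $Z$, $r_z$ and $\rho$ be as in Step 1 of the proof of Theorem \ref{conjugate}, which did not use the orientation. We claim that $N=\#Z\le C(\delta)$.

Suppose $\#Z_j\to\infty$. The balls $B(z,r_z/2)$ are disjoint, so there are $z_j\in Z_j$ with $\int_{B(z_j,r_{z_j}/2)}|H_j|^2d\mu_j\to0$. Rescale so that $r_{z_j}=1$. Start with $Y_j=\emptyset$ and repeat the following step. If, along a subsequence, there are balls $B_{t_j}(p_j)$ with $t_j\to0$, with $\dist(p_j,Y_j)$ bounded away from $0$, and over which $\int|H_j|^2d\mu_j>\eta$, pass to this subsequence and add $p_j$ to $Y_j$. The chosen balls are disjoint for large $j$, so the process stops after at most $32\pi/\eta$ steps. Then \eqref{allard} gives condition (2) of Lemma \ref{flat}.

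By Lemma \ref{reg}, $|A_j|\ge\varepsilon/2$ on a graphical disc of fixed radius about $z_j$, contained in $B(z_j,1/4)$. This disc contains a point $x_j$ whose image stays away from $Y_j$. After a translation, condition (1) holds too. This contradiction proves the claim.

\smallskip
\noindent\emph{Step 3.} We bound $\chi(\Sigma)$ in terms of $N$. Put
\[
D=\min_{z\in Z}\big(|f-f(z)|+r_z\big)\le\rho,\qquad V=\sum_{z\in Z}\frac{(f-f(z))^\top}{|f-f(z)|^2+r_z^2}.
\]
By \eqref{scale}, $|A|\le1/D$, and so $D|V|+D^2|\nabla V|\le CN$. Where $V\ne0$, the unit field $e=V/|V|$ satisfies $K=\dv(\nabla_ee-(\dv e)e)$. Let $\varphi$ be a cut-off function of $D|V|$, equal to $0$ for $D|V|\le\frac14$ and to $1$ for $D|V|\ge\frac12$. Write $K=\varphi K+(1-\varphi)K$ and integrate the first term by parts. This gives
\begin{equation}\label{euler}
|\chi(\Sigma)|\le CN^2\int_{\{D|V|\le1/2\}}D^{-2}d\mu .
\end{equation}

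Let $R$ be a large multiple of $N$. There are at most $N^2$ positive numbers $t$ of the form $r_z$ or $|f(z)-f(z')|$. For each of them, the set $\{t/R\le D\le Rt\}$ contributes at most $CNR^4$ to the integral in \eqref{euler}, by \eqref{mono2}.

Consider a point outside all these sets, and let $z$ realize $D$ there. Then $r_z<D/R$. If $z'$ satisfies $r_{z'}<D/R$ and $|f(z)-f(z')|<D/R$, its term in $V$ is within $C/(RD)$ of $(f-f(z))^\top/D^2$. For every other $z'$, one of these two numbers exceeds $RD$, and its term has norm at most $C/(RD)$. Hence
\[
D|V|\ge\frac{|(f-f(z))^\top|}D-\frac{CN}R .
\]
So $D|V|\le\frac12$ forces $|(f-f(z))^\perp|\ge D/2$, and then
\[
D^{-2}\le\frac{4|(f-f(z))^\perp|^2}{|f-f(z)|^4}.
\]
By \eqref{mono2}, such points contribute at most $CN$ to the integral. Therefore $|\chi(\Sigma)|\le C(\delta)$. This bounds $E(f)$, and Theorem \ref{main} bounds $\dim f$.

Finally take $\delta=8\pi-2\pi^2$. Since $\beta^3_1\le2\pi^2$, only pairs $(n,\gamma)$ with $\beta^n_\gamma\le2\pi^2$ affect the infimum. Their minimizers have genus and dimension at most $C(\delta)$, which gives the last assertion.
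\end{proof}

\section{Sharp order}\label{sec:sharp}
Inverting minimal surfaces with planar ends is a classical source of Willmore spheres. It shows that Theorem \ref{main} can be improved only in the constant.

\begin{pro}\label{sharp}
For every $k\ge2$ there is a Willmore sphere $f$ with $\W(f)=4\pi k$ and
\[
\dim f=2k=1+\frac1{8\pi}\int|A|^2d\mu .
\]
\end{pro}
\begin{proof}
The holomorphic curve $F(w)=\big(\frac1{w-1},\dots,\frac1{w-k}\big)\in\mathbb C^k$ is a minimal immersion of the Riemann sphere minus $k$ points. Take $P$ outside its image and put $f=(F-P)/|F-P|^2$. Near a pole we can write $F-P=G(t)/t$, with $G$ holomorphic and $G(0)\ne0$. So $f=\bar t\,G/|G|^2$ extends to a smooth immersion of $\mathbb S^2$, and it is Willmore by conformal invariance.

Since $F$ has $k$ ends of multiplicity one, its Gauss curvature has integral $4\pi(1-k)$. The form $|\mathring A|^2d\mu$ is conformally invariant, so $\int|\mathring A|^2d\mu=8\pi(k-1)$ for both $F$ and $f$. Hence $\W(f)=4\pi k$ and $E(f)=8\pi(2k-1)$.

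If $f$ lay in a hyperplane, then $F$ would lie in a sphere or a hyperplane. The first is impossible because $F$ is unbounded. The second is impossible because $\operatorname{Re}\sum_jc_j/(w-j)$ is constant only if all $c_j=0$.
\end{proof}

We do not know whether $\dim f\le C\W(f)$ holds for all closed Willmore surfaces. That would make the dimension in Corollary \ref{stab} independent of the genus.

\end{document}
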